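# Global weak solutions of the compressible Navier–Stokes equations with anisotropic, density-dependent and non-Newtonian viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finite-energy weak solutions of the three-dimensional periodic barotropic Navier–Stokes system, for arbitrary data and general viscosity laws. For Newtonian fluids the viscosity is a bounded, uniformly elliptic tensor that may depend on the density. Neither small anisotropy nor the Bresch–Desjardins relation is required. We cover the pressure $a\rho^\gamma$ for $\gamma>9/8$, and arbitrary locally Lipschitz pressures of growth $\gamma\ge 9/5$. We also prove existence for monotone non-Newtonian stresses of growth $r>11/5$, including power-law fluids. The proof replaces the effective viscous flux by a Stokes problem for the oscillations of an approximating sequence.

## 1. Results

On $Q=(0,T)\times\mathbb T^3$, with $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, consider
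$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\operatorname{div}S(\rho,\nabla u).\tag{1.1}$$
Throughout, $p$ is locally Lipschitz on $[0,\infty)$, $p(0)=0$, and for some $\gamma>1$
$$cz^\gamma-C\le p(z)\le C(1+z^\gamma).\tag{1.2}$$
Put $H(z)=z\int_1^zp(y)y^{-2}dy$. The data satisfy $0\le\rho_0\in L^\gamma$, $\int\rho_0>0$, $\mathbf m_0=0$ on $\{\rho_0=0\}$, and $|\mathbf m_0|^2/\rho_0\in L^1$.

The stress $S$ is continuous. For some $r\ge2$ and $\nu\ge0$, and every $K$, it satisfies
$$|S(z,M)|\le C(1+|M|^{r-1}),\qquad S(z,M):M\ge c|M^{\rm sym}|^r-C,\tag{1.3}$$
$$\big(S(z,M)-S(y,N)\big):(M-N)\ge\nu|\operatorname{tr}(M-N)|^2-C_K(1+|N|^r)\min(1,|z-y|^2)\tag{1.4}$$
for all $z\ge0$, $0\le y\le K$ and all matrices $M,N$. In particular $S(z,\cdot)$ is monotone.

Write $L^qX=L^q(0,T;X)$. Let $\mathcal B$ be the set of $b\in C^1[0,\infty)$ whose derivative has compact support.

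**Definition.** A *finite-energy weak solution* is a pair with $0\le\rho\in L^\infty L^\gamma$, $u\in L^rW^{1,r}$ and $\rho|u|^2\in L^\infty L^1$, having the following properties. The equations (1.1) and
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0,\qquad b\in\mathcal B,$$
hold in distributions, with initial values $\rho_0$, $\mathbf m_0$ and $b(\rho_0)$. For almost every $t$,
$$\int\Big(\tfrac12\rho|u|^2+H(\rho)\Big)(t)+\int_0^t\!\!\int S(\rho,\nabla u):\nabla u\le\int\Big(\frac{|\mathbf m_0|^2}{2\rho_0}+H(\rho_0)\Big).$$

**Theorem 1 (Newtonian fluids).** *Let $V$ be the space of all $3\times3$ matrices or the space of symmetric ones, and let $M_V$ be the orthogonal projection of $M$ onto $V$. Let $S(z,M)=A(z)M_V$, where the linear maps $A(z):V\to V$ are bounded and locally Lipschitz in $z\ge0$, and $A(z)M:M\ge c|M|^2$ on $V$. Assume one of the following:*

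*(a) $\gamma>9/8$, $p(z)=az^\gamma$ for large $z$, and $z|A'(z)|$ is bounded;*

*(b) $\gamma\ge9/5$.*

*Then (1.1) has a finite-energy weak solution, with $r=2$, for all data and every $T$.*

These stresses satisfy (1.3) and (1.4) with $r=2$ and $\nu>0$, because Young's inequality gives
$$\big(S(z,M)-S(y,N)\big):(M-N)\ge\nu|\operatorname{tr}(M-N)|^2-C|N|^2|A(z)-A(y)|^2.\tag{1.5}$$

**Theorem 2 (non-Newtonian fluids).** *Let $S$ satisfy (1.3) and (1.4), with*
$$r>\frac{11}5,\qquad\gamma>\max\Big\{\frac r{r-1},\ \frac{3(r-1)}{5r-11}\Big\}.\tag{1.6}$$
*If $\nu=0$, assume also that $p(z)=az^\gamma$. Then (1.1) has a finite-energy weak solution for all data and every $T$.*

**Examples.** Theorem 1 covers the geophysical operator $\mu_h(\partial_1^2+\partial_2^2)+\mu_v\partial_3^2+\lambda\nabla\operatorname{div}$ for all $\mu_h,\mu_v>0$ and $\lambda\ge0$, in particular for air ($\gamma=7/5$).

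It also covers $S=2\mu(\rho)\nabla^{\rm sym}u+\lambda(\rho)(\operatorname{div}u)I$ with bounded coefficients $\mu\ge c$ and $2\mu+3\lambda\ge0$. To see this, add $c((\operatorname{tr}M)I-M^T)$ to $S$. This makes $S$ coercive on all matrices and changes neither the equations nor the total dissipation.

Theorem 2 covers $S=\mu(\rho)(\epsilon+|\nabla^{\rm sym}u|^2)^{(r-2)/2}\nabla^{\rm sym}u$ for $\epsilon\ge0$, with $\mu$ locally Lipschitz and between two positive constants. Here $\nu>0$ if $\epsilon>0$.

### Previous results

*Constant isotropic viscosity.* Existence is due to Lions [L] for $\gamma\ge9/5$ and to Feireisl, Novotný and Petzeltová [FNP] for $\gamma>3/2$. Very recently Hong, Peng and Zhu [HPZ] reached $\gamma>4/3$, and Liu and Zhang [LZ] reached $\gamma>9/8$ on $\mathbb R^3$. Feireisl [F] allowed non-monotone pressure on a bounded range of densities. Bresch and Jabin [BJ] allowed it everywhere, provided $|p'(z)|\le Cz^{\tilde\gamma-1}$ and $\gamma>\frac35(\max(2,\tilde\gamma)+1)$.

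*Anisotropic viscosity.* For the full system, [BJ] treats a small perturbation of the isotropic tensor, with $\gamma>2+\sqrt{10}/2$. Bresch and Burtea treated the Stokes system [BB1] and the stationary system [BB2].

*Density-dependent shear viscosity.* The three-dimensional large-data theory without symmetry [VY, LX, BVY] requires the Bresch–Desjardins relation $\lambda=2(\rho\mu'-\mu)$.

*Non-Newtonian stresses.* Weak solutions were known for exponentially growing viscosity [M] and for a singular law that forces $\operatorname{div}u$ to be bounded [FLM]. For power laws there are dissipative solutions [AFN], and weak solutions of a Stokes model [PS] and of the stationary system [BS].

To my knowledge, Theorems 1 and 2 are the first large-data existence results for the full three-dimensional system in each of three settings: arbitrary anisotropy, density-dependent shear viscosity without a structural relation, and power-law stresses. Theorem 1(b) also removes the condition on $p'$ in [BJ]. We do not treat Newtonian fluids with $\gamma\le9/8$, viscosities that vanish or are unbounded as functions of $\rho$, or nonlinear stresses with $r\le11/5$.

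### Method

The effective viscous flux identity comes from testing the momentum equation with $\nabla\Delta^{-1}b(\rho_n)$. We use instead all sequences whose material derivatives stay bounded. This class is stable under both nonlinear functions and Riesz transforms. It is therefore large enough to show that the oscillations solve a Stokes problem and satisfy its energy identity (Sections 4 and 5). That identity prevents oscillations of the density from appearing (Section 6).

Several ingredients come from elsewhere.

- The approximation is a simplified form of the scheme of Chaudhuri, Mucha and Zatorska [CMZ].
- The commutator in Lemma 2.1 is the one underlying [L].
- The space in Section 4 is built as in Nguetseng's $\Sigma$-convergence [N].
- Controlling the pressure defect by an energy identity is the idea of [BB1] for the Stokes system.
- Lemma 7.1, its exponent $9/8$, and the use of a projected determinant inequality are due to [LZ]. We prove the version needed here.

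## 2. Calculus along a Sobolev flow

We write $\langle f\rangle$ for the spatial mean and $\Delta^{-1}$ for the mean-zero inverse Laplacian. The symbol $L^{1+}$ means $L^q(Q)$ for some $q>1$. A *mollifier* is spatial convolution with $\varepsilon^{-3}j(\cdot/\varepsilon)$, where $j\in C_c^\infty$ is fixed, even, nonnegative and of mass one. Fix a smooth nonincreasing $\eta$ with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$.

For $v\in L^rW^{1,r}$ and $f\in L^{r'}(Q)$ put
$$D_vf=\partial_tf+\operatorname{div}(fv)-f\operatorname{div}v.$$
We use two facts from [DL]. First, uniformly over mollifiers $J$,
$$\|D_vJf-JD_vf\|_{L^s_x}\le C\|\nabla v\|_{L^r_x}\|f\|_{L^q_x},\qquad\tfrac1s=\tfrac1r+\tfrac1q\le1.\tag{2.1}$$
Second, if $f$ is vector valued, $D_vf\in L^1(Q)$, and $F\in C^1$ has bounded gradient, then $D_vF(f)=\nabla F(f)\cdot D_vf$. Initial values are included by freezing $f$ and setting $v=0$ for $t<0$. We also use the distributional identity
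$$\partial_iD_vw=D_v\partial_iw+\partial_iv\cdot\nabla w.\tag{2.2}$$

**Lemma 2.1.** *Let $q<\infty$, $\frac1s=\frac1r+\frac1q<1$, $f\in L^rL^q$, $D_vf\in L^1L^s$, and $w=\nabla\Delta^{-1}f$. At almost every time,*
$$\|D_vw\|_{W^{1,s}}+\|D_v\nabla w\|_{L^s}\le C\big(\|D_vf\|_{L^s}+\|v\|_{W^{1,r}}\|f\|_{L^q}\big).$$

*Proof.* We have $\operatorname{div}w=f-\langle f\rangle$, $\operatorname{curl}w=0$, and $\frac d{dt}\langle f\rangle=\langle D_vf+f\operatorname{div}v\rangle$. By (2.2), the right-hand side bounds the divergence and curl of $D_vw$ in $L^s$. It also bounds the mean $\langle v\cdot\nabla w\rangle$ of $D_vw$. Apply the Calderón–Zygmund inequality, and then (2.2) again. ∎

All our systems have the form
$$\partial_t\rho+\operatorname{div}(\rho v)=-\sigma,\qquad\partial_t(\rho u)+\operatorname{div}(\rho u\otimes v)+\sigma u=\operatorname{div}\mathcal T.\tag{2.3}$$
Suppose $\rho u\in L^1(Q)\cap L^{r'}(W^{1,s})^*$ and $g\in L^rW^{1,s}$, and write $\langle\rho u,g\rangle$ for their duality pairing. If $|\rho u||g|\in L^1(Q)$, this pairing equals $\int_Q\rho u\cdot g$, as one sees by truncating and then mollifying $g$.

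**Lemma 2.2.** *Let $1<s<r$. Suppose the second equation in (2.3) holds with $\rho u\in L^\infty L^1\cap L^{r'}(W^{1,s})^*$, with $\rho|u||v|$ and $\sigma u$ integrable, and with $\mathcal T\in L^{1+}$. Let $\Phi$ have compact support in time, with $\Phi\in L^\infty W^{1,q}$ for all $q<\infty$ and $D_v\Phi\in L^rW^{1,s}$. Then*
$$\int_Q(\mathcal T:\nabla\Phi+\sigma u\cdot\Phi)=\langle\rho u,D_v\Phi\rangle.$$

*Proof.* For a mollifier $J$, the field $J\Phi$ has bounded gradient and $\partial_tJ\Phi\in L^rL^\infty$. Hence the formula holds for $J\Phi$. By (2.2), and (2.1) applied to $\nabla\Phi$, the fields $D_vJ\Phi$ are bounded in $L^rW^{1,s}$. They therefore converge weakly to $D_v\Phi$ as the scale of $J$ tends to zero. ∎

The rest of this section concerns Theorem 2 only. Let $r^*=3r/(3-r)$ if $r<3$, and let $r^*$ be finite and sufficiently large if $r\ge3$. Then (1.6) gives $1/\gamma+2/r^*<1$. Set
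$$\frac1{r_1}=\frac1r+\frac1{r^*},\qquad\mathcal X=L^{r/(r-2)}L^{r_1'},\qquad\mathcal Y=L^{r/(r-2)}L^{(r^*/2)'},\qquad\vartheta=\min(1,r-2).$$
The norms in the definition of a weak solution control $\rho u$ in $\mathcal X$. Indeed,
$$|\rho u|=(\rho|u|^2)^{\frac{1-\vartheta}2}\rho^{\frac{1+\vartheta}2}|u|^\vartheta,\qquad\frac{1-\vartheta}2+\frac{1+\vartheta}{2\gamma}+\frac\vartheta{r^*}+\frac1{r_1}\le1,$$
where the inequality follows from (1.6).

**Lemma 2.3.** *Let (2.3) hold with data $(\rho_0,\mathbf m_0)$. Assume $0\le\rho\in L^\infty L^\gamma$, $u,v\in L^rW^{1,r}$, $\mathcal T\in L^{r'}(Q)$, $\rho u,\rho v\in\mathcal X$ and $\sigma\in\mathcal Y$. With $\psi(t)=T-t$,*
$$\int_Q\psi\,\mathcal T:\nabla u\ \ge\ T\int\frac{|\mathbf m_0|^2}{2\rho_0}-\frac12\int_Q(\rho+\psi\sigma)|u|^2.\tag{2.4}$$
*Equality holds if the data are smooth and $\rho_0>0$.*

*Proof.* Let $Y=W^{1,r_1}\cap L^{r^*/2}$. Multiplication is bounded from $W^{1,r}\times W^{1,r}$ to $Y$. The equations give $\partial_t(\rho u)\in L^{r'}(W^{1,r})^*$ and $\partial_t\rho\in L^{r/(r-2)}Y^*$. With a subscript $h$ denoting translation in time,
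$$(\rho_hu_h-\rho u)\cdot(u_h+u)=\rho_h|u_h|^2-\rho|u|^2+(\rho_h-\rho)\,u\cdot u_h.$$
Divide by $h$, integrate in $x$, and let $h\to0$. The difference quotients converge in the dual spaces above, locally in time. Inserting the equations, we find that $\mathcal K=\frac12\int\rho|u|^2$ satisfies
$$\mathcal K'=-\int\big(\mathcal T:\nabla u+\tfrac12\sigma|u|^2\big).$$
Weak lower semicontinuity of $\int|\mathbf m|^2/\rho$ gives $\mathcal K(0+)\ge\int|\mathbf m_0|^2/2\rho_0$, and (2.4) follows.

For smooth data, extend $(\rho,u)$ by its initial value for $t<0$, with $v,\sigma,\mathcal T$ equal to zero there. The same argument shows that $\mathcal K$ is continuous across $t=0$. ∎

## 3. The approximation

Fix a large integer $m$, depending only on $r$ and $\gamma$. Let $0\le\kappa\le1$, and let $J$ be a mollifier or the identity. Problem $(\mathrm A_{\kappa,J})$ is (2.3) with
$$v=Ju,\qquad d=\kappa\rho^m,\qquad\sigma=\rho d,\qquad\mathcal T=S(\rho,\nabla u)-Jp(\rho)\,I.$$
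Solutions are defined as in Section 1, with two changes. The renormalized equation is
$$D_vb(\rho)=-\rho b'(\rho)(\operatorname{div}v+d),\tag{3.1}$$
and $\sigma(\frac12|u|^2+H'(\rho))$ is added to the dissipation. Problem $(\mathrm A_{0,I})$ is (1.1).

**Lemma 3.1.** *Let the data be smooth with $\rho_0>0$, and let $J$ be a mollifier. If $\kappa>0$ is small and $\kappa\rho_0^m\le1$, then $(\mathrm A_{\kappa,J})$ has a solution with $\rho$ and $v$ bounded, and*
$$\|\rho^\gamma+\rho|u|^2\|_{L^\infty L^1}+\|u\|_{L^rW^{1,r}}+\|d\rho^\gamma+\sigma|u|^2\|_{L^1(Q)}+\|d\|_{L^\infty L^{r-1}\cap L^r(Q)}\le C.\tag{3.2}$$
*The constant $C$ and the smallness threshold are independent of $J$ and $\kappa$. They depend on the data only through an upper bound for the energy and a lower bound for the mass.*

*Proof.* Use a Galerkin approximation of $u$ by trigonometric polynomials, and solve the density equation exactly by characteristics. The density is positive, so Schauder's theorem gives a local solution. It satisfies the energy equality.

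We have $H(z)\ge cz^\gamma-C$ and $z^{m+1}H'(z)\ge cz^{m+\gamma}-C$. With Korn's inequality, the energy equality bounds the first and third terms of (3.2), and $\|\nabla u\|_{L^r(Q)}$. In particular
$$\|\sigma\|_{L^{(m+\gamma)/(m+1)}(Q)}\le C\kappa^{(\gamma-1)/(m+\gamma)}.\tag{3.3}$$
For small $\kappa$, at least half of the mass therefore remains. Hence $\int\min(\rho,L)\ge c$ for some fixed $L$, and the mean of $u$ is controlled by
$$c|\langle u\rangle|\le\int\rho|u|+L\|u-\langle u\rangle\|_{L^1}.$$
The last term of (3.2) is bounded by Young's inequality and the identity
$$\frac d{dt}\int d^{r-1}+m(r-1)\int d^r=(1-m(r-1))\int d^{r-1}\operatorname{div}v.$$

For fixed $J$, all spatial derivatives of $v$ are bounded in $L^rL^\infty$. Thus $\rho$, $1/\rho$ and $\nabla\rho$ are bounded independently of the Galerkin dimension. Consequently so are $\|u\|_{L^\infty L^2}$ and $\partial_t\rho$, and the solutions exist up to time $T$.

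Along a subsequence, $\rho_N\to\rho$ uniformly. The equations give $u_N\to u$ in $C([0,T];L^2_{\rm weak})$, so $v_N\to v$ uniformly with all spatial derivatives. The limit solves the equations with the weak limit $\bar S$ of $S_N=S(\rho_N,\nabla u_N)$ in place of $S$.

In the linear case $\bar S=S(\rho,\nabla u)$. In the nonlinear case the Galerkin solutions satisfy (2.4) with equality. Lemma 2.3 and lower semicontinuity then give $\limsup\int_Q\psi S_N:\nabla u_N\le\int_Q\psi\bar S:\nabla u$, and Minty's argument identifies $\bar S$.

Finally, the viscous dissipation is lower semicontinuous because
$$\big(S_N-S(\rho_N,\nabla u)\big):(\nabla u_N-\nabla u)\ge0.\tag{3.4}$$
This yields the energy inequality. ∎

By (3.2) and (3.3), $\sigma$ and $\sigma u$ are bounded in $L^{1+}$. For fixed $\kappa>0$, (3.2) also bounds $\rho$ in $L^\infty L^{m(r-1)}\cap L^{mr}(Q)$.

In the setting of Theorem 2, and for fixed $\kappa>0$, it bounds $\sigma$ in $\mathcal Y$ as well. Indeed, interpolation bounds $d$ in $L^{r/\vartheta}L^q$ with $\frac1q=\frac\vartheta r+\frac{1-\vartheta}{r-1}$. We have $\frac1q+\frac2{r^*}<1$ because $r>11/5$, and for large $m$ the factor $\rho$ preserves this inequality.

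**Theorem 3 (compactness).** *Assume the hypotheses of Theorem 1 or Theorem 2. Let $(\rho_n,u_n)$ solve $(\mathrm A_{\kappa_n,J_n})$, with $\kappa_n>0$, and satisfy (3.2) uniformly. Let the data be smooth, with $0<\rho_{0,n}\to\rho_0$ in $L^\gamma$ and $\sqrt{\rho_{0,n}}u_{0,n}\to\mathbf m_0/\sqrt{\rho_0}$ in $L^2$. Suppose that either*

*(I) $\kappa_n=\kappa$ is fixed, the solutions come from Lemma 3.1, and the scales of $J_n$ tend to zero; or*

*(II) $J_n=I$ and $\kappa_n\to\kappa=0$.*

*Then a subsequence converges to a solution of $(\mathrm A_{\kappa,I})$ that satisfies (3.2), and $\rho_n\to\rho$ strongly in $L^1(Q)$.*

*Proof of Theorems 1 and 2.* Choose smooth approximations $\rho_{0,n}>0$ of $\rho_0$ and $w_n$ of $\mathbf m_0/\sqrt{\rho_0}$, and set $u_{0,n}=w_n/\sqrt{\rho_{0,n}}$. Choose $\kappa_n\to0$ as required in Lemma 3.1. For each $n$, that lemma and case (I) give a solution of $(\mathrm A_{\kappa_n,I})$. Now apply case (II). ∎

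It remains to prove Theorem 3. We use the following estimates, which are proved independently in Section 7.

**Proposition 3.2.** *In the setting of Theorem 3:*

*(i) $\rho_nu_n$ is precompact in $L^{r'}(W^{1,s})^*$ for some $s\in(1,r)$.*

*(ii) $p(\rho_n)$ is bounded in $L^{r'}(Q)$, except possibly in case (II) of Theorem 1. In that case it is bounded in $L^{1+}$, and $\rho_n$ is bounded in $L^2(Q)$ if $\gamma\ge9/5$.*

## 4. Limits that retain transported oscillations

Write $v_n=J_nu_n$, $D_n=D_{v_n}$ and $S_n=S(\rho_n,\nabla u_n)$. Pass to a subsequence along which all terms in the equations converge in distributions, $u_n$ and $v_n$ converge weakly to $u$ in $L^rW^{1,r}$, and
$$(\rho_n,\sigma_n,S_n,p(\rho_n))\rightharpoonup(\rho,\bar\sigma,\bar S,\bar p)\quad\text{in }L^{1+}.$$
Fix a free ultrafilter on $\mathbb N$. **All further limits in $n$ are taken along it**, so every precompact sequence converges.

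Let $\mathcal A$ be the space of sequences $f=(f_n)$ of functions on $Q$ such that
$$\sup_n\|f_n\|_{L^\infty L^q}<\infty\ \text{ for all }q<\infty,\qquad\sup_n\|D_nf_n\|_{L^rL^s}<\infty\ \text{ for all }s<r.$$
It contains the smooth functions, viewed as constant sequences. By (3.1) it contains $(b(\rho_n))$ for $b\in\mathcal B$. By Section 2 it is stable under three operations:

- composition with $C^1$ functions of several variables that have bounded gradient;
- the operators $J_n$;
- the operators $R_{ij}=\partial_i\partial_j\Delta^{-1}$.

**The averaged equations.** Each $f\in\mathcal A$ is precompact in $C([0,T];(W^{1,r})^*)$, by the Aubin–Lions–Simon lemma [Si]. If $f_n\rightharpoonup\bar f$, it follows that $f_nu_n$ and $f_nv_n$ converge weakly to $\bar fu$.

Apply this to truncations of $\rho_n$ and $\sigma_n$. The remainders are uniformly small, since (3.2) gives
$$\int_{\{\rho_n>k\}}(\rho_n+\sigma_n)|u_n|\le Ck^{(1-\gamma)/2}.$$
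We obtain $\rho_nu_n\rightharpoonup\rho u$ and $\sigma_nu_n\rightharpoonup\bar\sigma u$. In case (I), the high integrability of $\rho_n$ likewise gives $\rho_nv_n\rightharpoonup\rho u$.

By convexity, integrals of $\rho_n|u_n|^2$ and $\sigma_n|u_n|^2$ are lower semicontinuous. Proposition 3.2(i) and the remark before Lemma 2.2 then give $\rho_nu_n\otimes v_n\to\rho u\otimes u$ in distributions. Thus the limit satisfies (2.3) with $v=u$, source $\bar\sigma$, stress $\bar{\mathcal T}=\bar S-\bar pI$, and data $(\rho_0,\mathbf m_0)$.

**The space $\Omega$.** The uniformly bounded elements of $\mathcal A$ form an algebra $\mathcal A_b$. By Gelfand's theorem, its closure in $L^\infty(\mathbb N\times Q)$ is an algebra $C(\Omega)$, with $\Omega$ compact. This identification commutes with continuous functions. There is a finite Radon measure $\mathbb P$ on $\Omega$ with
$$\int_\Omega f\,d\mathbb P=\lim\int_Qf_n,\qquad f\in C(\Omega),$$
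and $\mathcal A_b$ is dense in $L^q(\Omega)$ for $q<\infty$.

The inclusion $C(\bar Q)\subset C(\Omega)$ defines a map $\Omega\to\bar Q$ that sends $\mathbb P$ to Lebesgue measure. We thus regard functions on $Q$ as functions on $\Omega$. Let $\mathbb E$ be the conditional expectation onto them, and put $F^\circ=F-\mathbb EF$.

Let $g=(g_n)$ be any sequence bounded in $L^q(Q)$, $1<q<\infty$. By duality there is a unique $\hat g\in L^q(\Omega)$ such that
$$\int_\Omega\hat gf\,d\mathbb P=\lim\int_Qg_nf_n\quad\text{for }f\in C(\Omega),\qquad\text{and}\qquad\|\hat g\|_{L^q}\le\lim\|g_n\|_{L^q}.\tag{4.1}$$
The inequality also holds for the $L^1$ norms. The weak limit of $g_n$ is $\mathbb E\hat g$.

Call $g$ *slow* if it can be approximated by elements of $C(\Omega)$ in the seminorm $\lim\|\cdot\|_{L^1}$. By truncation, $(\rho_n)$ and the elements of $\mathcal A$ are slow. A constant sequence $g\in L^q(Q)$ is slow, with $\hat g=g$.

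**Lemma 4.1.**

*(i) If $g$ is slow and vector valued, $F$ is continuous, and $F(g_n)$ is bounded in $L^{1+}$, then $F(g)$ is slow and $\widehat{F(g)}=F(\hat g)$.*

*(ii) If $g$ is slow and bounded in $L^q$, $h$ is bounded in $L^{\tilde q}$, and $1/q+1/\tilde q<1$, then $\widehat{gh}=\hat g\hat h$.*

*(iii) $R_{ij}$ and $(J_n)$ induce bounded symmetric operators $R_{ij}$ and $J$ on $L^q(\Omega)$, $1<q<\infty$. They commute with $g\mapsto\hat g$ for every bounded sequence $g$. The operator $J$ fixes functions on $Q$, and*
$$\mathbb E[F\,JG]=\mathbb E[G\,JF],\qquad\mathbb E|JF|^2\le\mathbb E|F|^2.\tag{4.2}$$

*Proof.* (i) For bounded Lipschitz $F$ this follows from (4.1) by approximation. In general, cut $F$ off outside a large ball and approximate it uniformly by Lipschitz functions. The remainder is uniformly small in $L^1$.

(ii) This is the definition when $g\in C(\Omega)$. In general, truncation shows that $g$ is approximable in the seminorm $\lim\|\cdot\|_{L^{\tilde q'}}$, because $\tilde q'<q$.

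(iii) Let $L_n$ be $R_{ij}$ or $J_n$. For $f\in\mathcal A_b$ set $Lf=\widehat{(L_nf_n)}$. By (4.1), $L$ extends to a bounded operator on $L^q(\Omega)$. Since $(L_nf_n)\in\mathcal A$, part (ii) gives
$$\lim\int_Q(L_ng_n)f_n=\lim\int_Qg_nL_nf_n=\int_\Omega\hat g\,Lf\,d\mathbb P.$$
This proves symmetry and $\widehat{Lg}=L\hat g$.

As the scales of $J_n$ tend to zero, $J$ fixes functions on $Q$ and commutes with multiplication by $C(\bar Q)$. It is a contraction on $L^2(\Omega)$. These facts give (4.2). ∎

We now set
$$\varrho=\widehat{\rho_n},\qquad P=p(\varrho),\qquad G=\widehat{\nabla u_n},\qquad\Sigma=\widehat{S_n},\qquad\delta=J\operatorname{tr}G^\circ.$$
The conditional expectations of these five functions are $\rho$, $\bar p$, $\nabla u$, $\bar S$ and $0$. Moreover $\widehat{\operatorname{div}v_n}=\operatorname{div}u+\delta$ and $\bar\sigma=\kappa\mathbb E\varrho^{m+1}$. Here and below, terms with a factor $\kappa$ are absent in case (II).

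## 5. The Stokes problem for the oscillations

**Proposition 5.1.** *We have $P^\circ\in L^{r'}(\Omega)$, $\Sigma=S(\varrho,G)$, and*
$$\mathbb E[P^\circ\delta]=\mathbb E[\Sigma^\circ:G^\circ]\quad\text{a.e. in }Q.\tag{5.1}$$

*Proof.* **Step 1: the equation.** Let $\Pi=\nabla\Delta^{-1}\operatorname{div}$, acting on matrix fields. It is built from the $R_{ij}$, so it acts on $L^q(\Omega)$. Since $\Pi$ fixes gradients, $\Pi G^\circ=G^\circ$. We claim that
$$\mathbb E\big[(\Sigma^\circ-JP^\circ I):\Pi f\big]=0\tag{5.2}$$
for every matrix $f$ with entries in $\mathcal A_b$.

Put $\phi_n=\Delta^{-1}\operatorname{div}f_n$. This sequence is bounded in $L^\infty W^{1,q}$ for all $q<\infty$. By Lemma 2.1, $D_n\phi_n$ is bounded in $L^rW^{1,s}$ for all $s<r$. Hence $\partial_t\phi_n$ is bounded in $L^rL^s$, and $\phi_n\to\phi$ uniformly.

Let $\zeta\in C_c^\infty(Q)$. The definition of $D_n$ and the uniform convergence of $\phi_n$ give $D_n(\zeta\phi_n)\to D_u(\zeta\phi)$ in distributions, hence weakly in $L^rW^{1,s}$. By Proposition 3.2(i),
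$$\langle\rho_nu_n,D_n(\zeta\phi_n)\rangle\to\langle\rho u,D_u(\zeta\phi)\rangle.$$
Apply Lemma 2.2 to the approximate equation and to the limit equation. The terms containing $\phi_n$ without derivatives converge, and we are left with
$$\lim\int_Q\zeta\,\mathcal T_n:\Pi f_n=\int_Q\zeta\,\bar{\mathcal T}:\nabla\phi.$$
Since $\nabla\phi=\mathbb E\Pi f$, this is (5.2).

**Step 2: integrability and the energy identity.** By Proposition 3.2(ii), $P\in L^{r'}(\Omega)$ unless $r=2$ and $J=I$. In that case take $f=gI$ with $g\in\mathcal A_b$. Then $\operatorname{tr}\Pi(g_nI)=g_n-\langle g_n\rangle$. The means $\langle g_n\rangle$ are bounded in $W^{1,r}(0,T)$, so they converge uniformly to a function of $t$. Thus (5.2) gives
$$\Big|\int_\Omega P^\circ g\,d\mathbb P\Big|=\Big|\int_\Omega\Sigma^\circ:\Pi(gI)\,d\mathbb P\Big|\le C\|g\|_{L^2(\Omega)}.$$
So $P^\circ\in L^{r'}(\Omega)$ in every case, and (5.2) extends by density to all $f\in L^r(\Omega)$. Taking $f=G^\circ$ and using (4.2) proves (5.1).

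**Step 3: the constitutive law.** In Theorem 1, Lemma 4.1 gives $\Sigma=A(\varrho)G_V$ directly.

In Theorem 2, (2.4) holds with equality for each $n$, and as an inequality for the limit. Lower semicontinuity gives
$$\lim\int_Q\psi\big(S_n:\nabla u_n-p(\rho_n)\operatorname{div}v_n\big)\le\int_Q\psi\big(\bar S:\nabla u-\bar p\operatorname{div}u\big).\tag{5.3}$$

We next exclude positive concentration of the pressure work. For large $k$ put
$$p^k(z)=p(z)(1-\eta(z/k))\ge0,\qquad N_k(z)=z\int_0^zp^k(y)y^{-2}dy.$$
Then $N_k'\ge0$ and $0\le N_k(z)\le Cz^\gamma1_{z\ge k}$. Each $\rho_n$ lies in $L^{mr}(Q)$, so (3.1) extends to $b=N_k$. It yields
$$\int_Q\psi\,p^k(\rho_n)\operatorname{div}v_n\le T\int N_k(\rho_{0,n}).$$
The right-hand side tends to zero as $k\to\infty$, uniformly in $n$. Apply Lemma 4.1 to the bounded function $p-p^k$, and let $k\to\infty$:
$$\lim\int_Q\psi\,p(\rho_n)\operatorname{div}v_n\le\int_Q\psi\big(\bar p\operatorname{div}u+\mathbb E[P^\circ\delta]\big).$$
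Together with (5.3) and (5.1), this gives
$$\lim\int_Q\psi\,S_n:\nabla u_n\le\int_\Omega\psi\,\Sigma:G\,d\mathbb P.$$

For a matrix $f$ with entries in $\mathcal A_b$, monotonicity and Lemma 4.1 now imply
$$0\le\lim\int_Q\psi\big(S_n-S(\rho_n,f_n)\big):(\nabla u_n-f_n)\le\int_\Omega\psi\big(\Sigma-S(\varrho,f)\big):(G-f)\,d\mathbb P.$$
By (1.3) and density, the last integral is nonnegative for all $f\in L^r(\Omega)$. Take $f=G\pm\varepsilon g$, divide by $\varepsilon$, and let $\varepsilon\to0$. This gives $\Sigma=S(\varrho,G)$. ∎

Since $\mathbb EG^\circ=0$, we may rewrite (5.1) as
$$\mathbb E[P^\circ\delta]=\mathbb E\big[(S(\varrho,G)-S(\rho,\nabla u)):(G-\nabla u)\big].\tag{5.4}$$

## 6. The density does not oscillate

**Proposition 6.1.** *$\varrho=\rho$ almost everywhere on $\Omega$.*

*Proof.* Let $O=\{\mathbb E|\varrho-\rho|>0\}\subset Q$. Since $\varrho\ge0$, we have $\varrho=0$ wherever $\rho=0$. It therefore suffices to prove $\int_O\rho=0$.

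**Step 1: a defect function.** Fix $K>1$ and choose an auxiliary pressure $p_*$ as follows.

- If $p(z)=az^\gamma$ for large $z$, let $p_*(z)=az^\gamma$ for all $z$.
- Otherwise let $p_*$ be locally Lipschitz, with $p_*(z)=z^2$ on $[0,2K]$, $p_*\ge4K^2$ on $[2K,\infty)$, and $p_*=p$ for large $z$.

In both cases $g=p_*-p$ is Lipschitz with compact support, and $g=0$ if $\nu=0$. Put $B(z)=z\int_0^zp_*(y)y^{-2}dy$, so that $zB'-B=p_*$. Let $\omega(h)=h^2$ for $|h|\le1$ and $\omega(h)=|h|^\gamma$ otherwise. For $y\in[1/K,K]$ and $z\ge0$,
$$B(z)-B(y)-B'(y)(z-y)\ge c_K\,\omega(z-y),\qquad(B'(z)-B'(y))(z-y)\ge0.\tag{6.1}$$
This is clear for the first choice. For the second, $B=z^2$ on $[0,2K]$ and $B'\ge4K$ beyond $2K$. The first expression in (6.1) equals $z\int_y^z(p_*(x)-p_*(y))x^{-2}dx$, which gives the required lower bound for $z\ge2K$.

Define $W=\mathbb EB(\varrho)-B(\rho)$. On the set $U_K=\{1/K\le\rho\le K\}$ we have
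$$W\ge c_K\,\mathbb E\omega(\varrho-\rho),\tag{6.2}$$
and there $W>0$ exactly on $O$.

**Step 2: its equation.** For $b\in\mathcal B$, the limit of (3.1) is
$$D_u\mathbb Eb(\varrho)=-\mathbb E[\varrho b'(\varrho)]\operatorname{div}u-\mathbb E[(\varrho b'(\varrho)-b(\varrho))\delta]-\kappa\mathbb E[\varrho^{m+1}b'(\varrho)],\tag{6.3}$$
with initial value $b(\rho_0)$.

Let $\Phi(y,w)$ be $C^1$, bounded, and with bounded gradient. Assume that it vanishes for $w=0$ and for $y\notin[1/K,K]$. We claim that, for almost every $t$,
$$\int\Phi(\rho,W)(t)=\int_0^t\!\!\int\big[(\Phi-\rho\Phi_y)\operatorname{div}u-\Phi_y\bar\sigma+\Phi_w\mathcal R\big],\tag{6.4}$$
where, on $U_K$,
$$\mathcal R=-\big(\mathbb E[\varrho B'(\varrho)]-\rho B'(\rho)\big)\operatorname{div}u-\mathbb E[p_*(\varrho)\delta]-\kappa\mathbb E\big[\varrho^{m+1}(B'(\varrho)-B'(\rho))\big].$$

To prove this, put
$$I_k(z)=\int_0^z\eta(y/k)\,dy,\qquad B_k(z)=\int_0^zB'(y)\eta(y/k)\,dy.$$
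Apply (6.3) to $I_k$ and $B_k$. Then apply the chain rule to $F(\mathbb EI_k(\varrho),\mathbb EB_k(\varrho))$, where $F(y,w)=\Phi(y,w-B(y))$.

Only the set $\{\mathbb EI_k(\varrho)\le K\}$ contributes. For $k\ge2K$, Markov's inequality gives $\mathbb E1_{\varrho\le2K}\ge\frac12$ on this set. Hence $|\bar p|\le C_K+2\mathbb E|P^\circ|$ there, and
$$1+\varrho^\gamma\le C_K\big(1+\mathbb E|P^\circ|+|P^\circ|\big).$$
The right-hand side belongs to $L^{r'}(\Omega)$ by Proposition 5.1. Also $\operatorname{div}u,\delta\in L^r(\Omega)$ and $\kappa\varrho^{m+\gamma}\in L^1(\Omega)$. All terms are therefore dominated, and $k\to\infty$ gives (6.4). The initial term is $\Phi(\rho_0,0)=0$.

**Step 3: a one-sided bound.** We show that
$$\mathcal R\le C_K(1+|\nabla u|^r)\,W\quad\text{on }U_K.\tag{6.5}$$
The functions $B'$ and $zB'$ are smooth near $[1/K,K]$ and are $O(1+z^\gamma)$. Taylor's formula, $\mathbb E(\varrho-\rho)=0$ and (6.2) give
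$$|\mathbb EB'(\varrho)-B'(\rho)|+|\mathbb E[\varrho B'(\varrho)]-\rho B'(\rho)|\le C_KW.$$
This bounds the first term of $\mathcal R$. It also bounds the third from above, because by (6.1) that term only increases when $\varrho^{m+1}$ is replaced by $\rho^{m+1}$.

For the second term, use (5.4), (1.4) and (4.2):
$$-\mathbb E[p_*(\varrho)\delta]\le-\nu\,\mathbb E\delta^2+C_K(1+|\nabla u|^r)\,\mathbb E\min(1,|\varrho-\rho|^2)-\mathbb E[(g(\varrho)-g(\rho))\delta].\tag{6.6}$$
The last term vanishes if $\nu=0$, and is handled by Young's inequality if $\nu>0$. Now (6.2) gives (6.5).

**Step 4: conclusion when $\rho\in L^{r'}(Q)$.** Let $\beta$ be smooth and nondecreasing, with $\beta=0$ on $(-\infty,0]$ and $\beta=1$ on $[1,\infty)$. For integers $j,k\ge2$ put
$$\beta_\varepsilon(w)=\beta(w/\varepsilon),\qquad\Theta(y)=y\,\eta(y/k)\,(1-\eta(jy)).$$
Then
$$|\Theta-y\Theta'|\le Cy\,(1_{y\le2/j}+1_{y\ge k}),\qquad\Theta'\ge-C1_{y\ge k}.$$

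Take $K=\max(j,2k)$ and $\Phi=\Theta(y)\beta_\varepsilon(w)$ in (6.4). The function $W\beta_\varepsilon'(W)$ is uniformly bounded and tends to zero pointwise as $\varepsilon\to0$. By (6.5) and dominated convergence,
$$\int_O\Theta(\rho)\le C\int_{\{\rho\le2/j\}}\rho|\operatorname{div}u|+C\int_{\{\rho\ge k\}}\big(\rho|\operatorname{div}u|+\bar\sigma\big).$$
Here $C$ does not depend on $j$ or $k$. Since $\rho\operatorname{div}u$ is integrable, letting $j,k\to\infty$ gives $\int_O\rho=0$.

**Step 5: the remaining case.** By Proposition 3.2(ii), only case (II) of Theorem 1(a) remains. Now $\kappa=0$, $r=2$ and $B=az^\gamma/(\gamma-1)$, so
$$\mathcal R=-\gamma W\operatorname{div}u-\mathbb E[p_*(\varrho)\delta].$$
On $\{\rho>0\}$ put $Z=W/\rho^\gamma$. By homogeneity, $Z\ge c\,\mathbb E\min(1,|\varrho/\rho-1|^2)$. The functions $A$, $g$, $zA'$ and $zg'$ are bounded, so
$$|A(z)-A(y)|+|g(z)-g(y)|\le C\min(1,|z/y-1|).$$
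Using (1.5) in place of (1.4) in (6.6), we obtain
$$-\mathbb E[p_*(\varrho)\delta]\le C(1+|\nabla u|^2)Z,\tag{6.7}$$
with $C$ independent of $K$.

We also have $W\in L^2(Q)$. Indeed, let $M=\mathbb E\varrho^\gamma$ and $\varsigma=\mathbb E|\varrho^\gamma-M|$. Where $M>0$, the inequality $t^{1/\gamma}\ge1-|t-1|$ gives $\rho\ge M^{1/\gamma}(1-\varsigma/M)$. Hence $M-\rho^\gamma\le\gamma\varsigma$. Finally, $\varsigma\le C(1+\mathbb E|P^\circ|)\in L^2(Q)$.

Take $\Phi=\Theta(y)\beta_\varepsilon(w/y^\gamma)$ in (6.4). The two terms containing $\beta_\varepsilon'\operatorname{div}u$ cancel. We have $\Theta(\rho)\rho^{-\gamma}\le j^{\gamma-1}$, and $\rho\beta_\varepsilon(Z)\le CW/\varepsilon$ where $\rho\ge1$. Therefore (6.7) gives
$$\int_Q\Theta(\rho)\beta_\varepsilon(Z)\le\frac Cj+\frac C\varepsilon\int_{\{\rho\ge k\}}W|\operatorname{div}u|+Cj^{\gamma-1}\int_{\{\rho>0\}}(1+|\nabla u|^2)Z\beta_\varepsilon'(Z).$$
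Let $k\to\infty$, then $\varepsilon\to0$, then $j\to\infty$. Again $\int_O\rho=0$. ∎

**Proof of Theorem 3.** By Lemma 4.1(i),
$$\lim\int_Q|\rho_n-\rho|=\int_\Omega|\varrho-\rho|\,d\mathbb P=0.$$
So an ordinary subsequence converges in $L^1$ and almost everywhere. We have $\bar p=p(\rho)$ and $\bar\sigma=\kappa\rho^{m+1}$, and (6.3) becomes the renormalized equation.

Since $P^\circ=0$, (5.1) gives $\mathbb E[\Sigma:G]=\bar S:\nabla u$. Hence, almost everywhere in $Q$ and for every matrix $M$,
$$0\le\mathbb E\big[(S(\rho,G)-S(\rho,M)):(G-M)\big]=(\bar S-S(\rho,M)):(\nabla u-M).$$
Letting $M$ approach $\nabla u$ from every direction gives $\bar S=S(\rho,\nabla u)$.

The energy inequality and (3.2) pass to the limit. Use convexity for the kinetic terms, Fatou's lemma for functions of the density, and (3.4) for the viscous dissipation. ∎

## 7. Momentum and pressure estimates

This section proves Proposition 3.2. We use Serre's inequality [Se]: a symmetric positive semidefinite field $\mathbf A\in W^{1,1}(\mathbb T^3)$ satisfies
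$$\int(\det\mathbf A)^{1/2}\le C\big(\|\mathbf A\|_{L^1}+\|\operatorname{div}\mathbf A\|_{L^1}\big)^{3/2}.\tag{7.1}$$
This periodic form follows from the compactly supported one by a cutoff.

**Lemma 7.1** (after [LZ]). *Let $r=2$ and $\gamma>9/8$. There is $\alpha>0$ such that solutions of $(\mathrm A_{\kappa,I})$ satisfying (3.2) obey $\|\rho u\|_{L^2H^{-1+\alpha}}\le C$, uniformly in $\kappa$.*

*Proof.* We use only the $L^2$ bound on $S$. We may assume that $S$ is symmetric: replace it by $\nabla\phi+\nabla\phi^T-(\operatorname{div}\phi)I$ with $\phi=\Delta^{-1}\operatorname{div}S$, which has the same divergence.

**Choice of frame.** Put $[f]_\xi(x)=\int_0^Tf(t,x+t\xi)\,dt$. If $S_k(t)$ are the Fourier coefficients of $S$, those of $[S]_\xi$ are $\int_0^TS_k(t)e^{2\pi itk\cdot\xi}dt$. Plancherel's theorem in $t$ gives
$$\int_{|\xi|\le1}\|[S]_\xi\|_{H^{1/2}}^2\,d\xi\le C\|S\|_{L^2(Q)}^2.$$
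By Chebyshev's inequality, $\|[S]_\xi\|_{H^{1/2}}\le C$ for two vectors $\xi_1,\xi_2$ of the unit ball with $|\xi_1-\xi_2|\ge\frac12$.

It suffices to estimate $\rho(u-\xi_i)$ for $i=1,2$, since their difference controls $\rho$. By Galilean invariance we may take $\xi_i=0$, and we write $[f]=[f]_0$.

**A determinant bound.** Let $e=\rho|u|^2$ and $p_+=p(\rho)+C_0\ge c\rho^\gamma$. Integrating the momentum equation in time shows that
$$\operatorname{div}\big([\rho u\otimes u]+[p_+]I-[S]\big)$$
is bounded in $L^1$. For $0<\ell<\frac12$, let a subscript $\ell$ denote convolution with $(8\pi\ell^3)^{-1}e^{-|x|/\ell}$. Its Fourier multiplier is $(1+4\pi^2\ell^2|k|^2)^{-2}$.

Split $[S]_\ell$ into dyadic Fourier blocks $g_0,\dots,g_N$ and a high-frequency remainder $g_*$, where $2^N\sim\ell^{-2}$. Set
$$h=\sum_{j=0}^N(1+|g_j|^2)+|g_*|\ \ge\ |[S]_\ell|.$$
We have $\|\nabla|g_j|^2\|_{L^1}\le C2^j\|g_j\|_{L^2}^2$ and $\|g_*\|_{H^1}\le C\ell^{-1}2^{-N/2}$. The $H^{1/2}$ bound therefore gives $\|h\|_{W^{1,1}}\le C|\log\ell|$.

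Apply (7.1) to $\mathbf A=[\rho u\otimes u]_\ell+[p_+]_\ell I+(hI-[S]_\ell)$. Since $\det\mathbf A\ge[e]_\ell[p_+]_\ell^2$, we obtain
$$\int[e]_\ell^{1/2}[p_+]_\ell\,dx\le C|\log\ell|^{3/2}.\tag{7.2}$$

**Persistence of high density.** We have $e_\ell\le C\ell^{-3}$ and $\sigma\ge0$. The gradient of the kernel is bounded by $\ell^{-1}$ times the kernel. Hence
$$\partial_t\rho_\ell\le\ell^{-1}(\rho_\ell e_\ell)^{1/2}\le C\ell^{-5/2}\rho_\ell^{1/2}.$$
For $R>0$ let $\tau=c\ell^{5/2}R^{1/2}$, with $c$ small, and let $U=\{t>\tau,\ \rho_\ell\ge R\}$. If $(t,x)\in U$, then $\rho_\ell(\cdot,x)\ge R/4$ on $(t-\tau,t)$. By Jensen's inequality, $[p_+]_\ell(x)\ge cR^\gamma\tau$. At such $x$,
$$[1_Ue_\ell]\le C\ell^{-3}R^{-\gamma}[p_+]_\ell\le C\ell^{-3}R^{-2\gamma}\tau^{-1}[p_+]_\ell^2.$$
Take the geometric mean with $[1_Ue_\ell]\le[e]_\ell$ and use (7.2). The times $t\le\tau$ contribute at most $C\tau$, so
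$$\int_{\{\rho_\ell\ge R\}}e_\ell\le C\min\big(1,\ |\log\ell|^{3/2}\ell^{-11/4}R^{-\gamma-1/4}\big)+C\ell^{5/2}R^{1/2}.$$
Integrate in $R$, using $\rho_\ell\le C\ell^{-3/\gamma}$:
$$\int_Q|(\rho u)_\ell|^2\le\int_Q\rho_\ell e_\ell\le C|\log\ell|^{3/2}\ell^{-\frac{11}{4\gamma+1}}+C\ell^{\frac52-\frac9{2\gamma}}.$$
Both exponents exceed $-2$ when $\gamma>9/8$. Summing over dyadic $\ell$ proves the lemma. ∎

**Proof of Proposition 3.2(i).** The time derivatives of $\rho_nu_n$ are bounded in $L^1H^{-3}$. By [Si], it suffices to bound $\rho_nu_n$ in $L^{r'}X$ for a space $X$ compactly embedded in $(W^{1,s})^*$, with $s<r$ close to $r$.

- In Theorem 2, take $X=L^{2\gamma/(\gamma+1)}$, using $1/\gamma+2/r^*<1$.
- In case (I) of Theorem 1, take $X=L^{2m/(m+1)}$.
- In case (II) of Theorem 1, take $X=H^{-1+\alpha}$, by Lemma 7.1. ∎

**Proof of Proposition 3.2(ii).** Case (I) follows from the bound on $\rho_n$ in $L^{mr}(Q)$.

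In case (II), drop the index $n$. With $I_k$ as in Section 6 and $0<\theta\le\gamma$, put
$$b=(1+I_k(\rho))^\theta,\qquad w=\nabla\Delta^{-1}b.$$
Since $I_k$ is concave, (3.1) gives $|D_ub|\le\theta b(|\operatorname{div}u|+d)$. Let $\chi\in C_c^\infty(0,T)$ satisfy $0\le\chi\le1$ and $\|\chi'\|_{L^1}\le2$. Lemma 2.2 gives
$$\int_Q\chi\,p(\rho)b=\int_Q\chi\big(p(\rho)\langle b\rangle+S:\nabla w+\sigma u\cdot w\big)-\int_Q\chi'\rho u\cdot w-\langle\rho u,\chi D_uw\rangle.\tag{7.3}$$
The term containing $\langle b\rangle$ is bounded by (3.2). We bound the others independently of $\chi$, $k$ and $n$, and then let $\chi\to1$ and $k\to\infty$.

*Theorem 1.* Choose $q\ge9$ such that $\rho u$ is bounded in $L^2(W^{1,s})^*$, where $\frac1s=\frac12+\frac1q$. Take $\theta=\gamma/q$. Then $b$ and $\nabla w$ are bounded in $L^\infty L^q$, and $w$ is bounded. By Lemma 2.1, $D_uw$ is bounded in $L^2W^{1,s}$. All terms on the right of (7.3) are bounded, so $\rho$ is bounded in $L^{\gamma+\gamma/q}(Q)$.

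If $\gamma\ge9/5$ we may take $q=9$, because $\rho u$ is bounded in $L^2L^{18/13}$ and $W^{1,18/11}\subset L^{18/5}$. Then $\gamma+\gamma/q\ge2$.

*Theorem 2.* Take $\theta=\gamma/(r-1)$ and put $X=\|b\|_{L^r(Q)}$. The viscous term is at most $CX$. Lemma 2.1 with $q=r$, and the embedding $W^{1,r/2}\subset L^{r_1}$, give
$$\|D_uw\|_{L^{r/2}L^{r_1}}+\|d\,w\|_{L^{r/2}L^{r_1}}\le CX.$$
Since $\rho u$ is bounded in $\mathcal X$, the material term and the damping term are also at most $CX$.

Finally, $b$ is bounded in $L^\infty L^{r-1}$, and (1.6) gives $W^{1,r-1}\subset L^{2\gamma/(\gamma-1)}$. So the term containing $\chi'$ is bounded.

As $b^{r-1}\le(1+\rho)^\gamma$, (7.3) yields $X^r\le C(1+X)$. Thus $\rho$ is bounded in $L^{\theta r}(Q)=L^{\gamma r'}(Q)$. ∎
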